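\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prob}{Problem}

\DeclareFontEncoding{OT2}{}{}
\newcommand{\Sha}{\mbox{\fontencoding{OT2}\fontfamily{wncyr}\fontseries{m}\fontshape{n}\selectfont Sh}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\ee}{\mathfrak{e}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\ab}{\mathrm{ab}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Res}{Res}
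\DeclareMathOperator{\Tr}{Tr}

\title{Metabelian points on genus one curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Mazur has suggested that every genus one curve over $\Q$ should have a point over a metabelian extension of $\Q$. We prove this for every curve whose Jacobian has non-integral $j$-invariant, with no hypothesis on local points, on the period or on the rank. The same holds over any totally real field when the Jacobian is modular. It also holds for torsors of any dimension under semistable modular abelian varieties with a place of bad reduction.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Notation and conventions}
For a field $k$ we write $\g_k$ for its absolute Galois group and $k^{\ab}$ for its maximal abelian extension. A \textbf{metabelian point} of a $k$-variety is a point over $(k^{\ab})^{\ab}$. A \textbf{solvable point} is a point over a solvable Galois extension of $k$.

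Torsors under an abelian variety $A_{/k}$ are identified with classes $\xi\in H^1(k,A)$. The \textbf{period} is the order of $\xi$. An extension \textbf{splits} $\xi$ if $\xi$ restricts to zero over it. Over a number field, the \textbf{support} of $\xi$ is the set of places where it is nonzero.

The letter $p$ denotes a prime, and $\delta_n:A(k)\to H^1(k,A[p^n])$ is the Kummer map. Over a local field $E$, let $A^0(E)$ be the group of points reducing to the identity component of the N\'eron model. We call a class in $H^1(E,A[p^n])$ \textbf{connected} if it lies in $\delta_n(A^0(E))$. This property is preserved by finite extension of $E$. In the case of good reduction and residue characteristic $\neq p$, it means unramified.

Let $k$ be totally real. We call $A_{/k}$ \textbf{modular} if $\End(A)\otimes\Q$ contains a totally real field $L$ of degree $\dim A$, and almost all the Frobenius traces $a_v\in L$ are, under an embedding $L\to\C$, the Hecke eigenvalues of a cuspidal automorphic representation $\pi$ of $\mathrm{PGL}_2$ over $k$ of parallel weight $2$. We put $\OO=L\cap\End(A)$. We use local-global compatibility for $\pi$ \cite{Ca,Ta} and solvable base change \cite{La} without further comment.

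\subsection{Statement of the main results}

\begin{theorem}\label{T1}
Let $C_{/\Q}$ be a genus one curve whose Jacobian has $j$-invariant not in $\Z$. Then $C$ has a metabelian point.
\end{theorem}

\begin{theorem}\label{T2}
Let $k$ be totally real, and let $A_{/k}$ be a modular abelian variety which fails to have potentially good reduction at some place $v_0$. Let $X$ be a torsor under $A$. If $\dim A>1$, assume that $A$ is semistable at the places dividing the period of $X$. Then $X$ has a metabelian point.
\end{theorem}

\begin{theorem}\label{T3}
Let $k$ be totally real, and let $A_{/k}$ be a modular abelian variety which fails to have potentially good reduction at some place. Then every torsor under $A$ has a solvable point.
\end{theorem}

\subsection{Discussion of the results}
A genus one curve over $\Q$ need not have a point over $\Q^{\ab}$. Clark \cite{Cl} observed that $X^3+2Y^3+4Z^3=0$ has none, because any field over which it has a point has ramification index divisible by $3$ above $2$. The same is true of every cubic congruent to this one modulo $8$, and such a cubic can have nodal reduction at another prime. So ``metabelian'' cannot be replaced by ``abelian'' in Theorem \ref{T1}. Mazur's suggestion that metabelian points always exist is recorded in \cite[\S4.6]{Cl}.

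P\'al \cite{Pa1,Pa2} has made the related conjecture that a genus one curve over any field has a solvable point. The principal result over number fields is that of \c{C}iperiani and Wiles \cite{CW}: a genus one curve over $\Q$ which has points everywhere locally and has semistable Jacobian has a solvable point. Kim \cite{Ki} has recently reproved part of this, with better control of the field, by way of Kolyvagin's conjecture.

A semistable elliptic curve over $\Q$ has a prime of multiplicative reduction, so Theorem \ref{T1} contains the theorem of \cite{CW}. The main gain is that it applies to all of $H^1(\Q,E)$. This group is infinite, whereas its locally trivial part is conjecturally finite. Theorem \ref{T2} applies, for instance, to every torsor under every newform quotient of $J_0(N)$ with $N$ squarefree. We do not settle Mazur's question for Jacobians with integral $j$-invariant, which have density zero; see \S4.

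\subsection{Remarks on the method and on prior work}
Our points are defined over ring class fields of a CM field $K$ which is abelian over $k$. That derived Heegner points can generate Selmer groups is due to Kolyvagin \cite{Ko} (see also \cite{Mc}). The idea of using them along an anticyclotomic tower to split torsors in arbitrary rank is due to \c{C}iperiani and Wiles. We run the Euler system argument on Shimura curves with bounded error terms, as Nekov\'a\v{r} does in \cite{Ne}. Our nonvanishing statement is a variant of the theorem of Cornut and Vatsal \cite{CV}, and its derivation from the Andr\'e--Oort conjecture follows Cornut \cite{Co} and Aflalo--Nekov\'a\v{r} \cite{AN}.

The difficulty peculiar to Mazur's question is a conflict of signs. Removing the local obstructions generally forces the real subfield of $K$ to have even degree, so that the root number $-1$ must come from $v_0$. But the torsor may be obstructed at $v_0$ as well, and removing that obstruction brings in characters of root number $+1$, for which there are no CM points. We get around this by giving $v_0$ very many prime divisors in $K$ and approximating, modulo a power of $p$, characters of the wrong sign by characters of the right one.

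\subsection{Organization of the paper}
Section 2 leads up to a criterion for a class to be split by $K^{\ab}$ (Theorem \ref{crit}). In Section 3 we construct $K$ and prove the three theorems. Section 4 lists some open problems.

\section{On ring class fields and CM points}

In this section $F\neq\Q$ is totally real, $K/F$ is a CM quadratic extension, $\tau\in\g_F$ is a complex conjugation, and $A_{/F}$ is modular, with automorphic representation $\pi$. Let $\Sigma_0$ be the set of primes of $F$ which do not split in $K$ and at which $\pi$ is not a principal series. We assume:
\begin{quote}
$\Sigma_0\ne\emptyset$, and $A$ has split toric reduction over $K_w$ for all $w\in\Sigma_0$.
\end{quote}
Thus for $w\in\Sigma_0$, $\pi_w$ is the twist of the Steinberg representation by a character which is trivial on norms from $K_w$. Hats denote finite ad\`eles, and $K_v=K\otimes_FF_v$.

\subsection{Levels}
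A \textbf{level} is an open subgroup $Z\subset\widehat K^\times$ which contains $\widehat F^\times$, is compact modulo $\widehat F^\times$, and is a restricted product of local groups $Z_v$. We also require that $Z_v\subset F_v^\times(1+v\OO_{K_v})$ for two primes $v$ not dividing the number of roots of unity in $K$. Let $K[Z]$ be the class field of $K^\times Z$. It is Galois over $F$, and $\tau$ acts on $\Gal(K[Z]/K)$ by inversion. If $Z_v=K_v^\times$, then $v$ splits completely in $K[Z]/K$.

Suppose $x\in K^\times$ lies in $Z\cdot\OO_{K_v}^\times$ for some $v$. Then $x/\bar x$ is a root of unity congruent to $1$ modulo one of the two primes, so $x\in F^\times$. It follows that for levels $Z'\subset Z$,
\[\Gal(K[Z']/K[Z])=\prod_v Z_v/Z'_v,\]
and that $K[Z']/K[Z]$ is unramified at each $v$ with $Z'_v=Z_v$.

For almost all primes $\ell$ of $F$, $\ell$ is unramified in $K$ and $Z_\ell=F_\ell^\times\OO_{K_\ell}^\times$. For such $\ell$, let $Z(\ell)$ be obtained by replacing $Z_\ell$ with $F_\ell^\times(1+\ell\OO_{K_\ell})$. Then $K[Z(\ell)]/K[Z]$ is cyclic and totally ramified above $\ell$. Its degree is $N\ell-1$ if $\ell$ splits in $K$ and $N\ell+1$ if $\ell$ is inert. We define $Z(\n)$ for squarefree $\n$ in the same way.

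\subsection{Approximation in the ring class tower}
We use Poitou--Tate duality \cite[\S I.4]{Mi} in two forms. Let $H$ be a totally imaginary number field and $W$ a finite $\g_H$-module with Cartier dual $W^*$. First, $\Sha^2(H,W)$ is dual to $\Sha^1(H,W^*)$, with restriction adjoint to corestriction. The second form is the following.

\begin{lemma}\label{PT}
Let $S$ be a finite set of primes of $H$ containing those which divide $\#W$ or ramify in $W$. Let $Q$ be a set of primes disjoint from $S$. Suppose that $(z_v)\in\prod_{v\in S}H^1(H_v,W)$ is orthogonal to every class in $H^1(H,W^*)$ which is trivial at all primes of $Q$. Then $(z_v)$ is the localization of a class in $H^1(H,W)$ unramified outside $S\cup Q$.
\end{lemma}

\begin{proof}
Only finitely many classes in $H^1(H,W^*)$ are unramified outside $S$, so their triviality on $Q$ can be tested on a finite subset $Q_0$. Apply the Poitou--Tate sequence with no local condition at $Q_0$.
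\end{proof}

Let $S$ be a finite set of primes of $F$ containing those above $p$ and those of bad reduction. An \textbf{$S$-refinement} of a level $Z$ is a level $Z'\subset Z$ with $Z'_v=Z_v$ for all $v\in S$.

\begin{lemma}\label{approx}
Let $H=K[Z]$ and $W=A[p^n]$. Each of the following holds over $K[Z']$ for some $S$-refinement $Z'$.
\begin{itemize}
\item[(a)] A given element of $\Sha^2(H,W)$ vanishes.
\item[(b)] Given classes $z_v\in H^1(H_v,W)$ for $v$ above $S$, there is a global class, unramified outside $S$, whose localizations above $S$ are the restrictions of the $z_v$.
\item[(c)] Let $\tilde\xi\in H^1(H,W)$ be unramified outside $S$, with $\tilde\xi_v=\delta_n(u_v)$ for $v$ above $S$, and let $a\geq0$. Then $\tilde\xi$ lifts along $p^a:A[p^{n+a}]\to W$ to a class $\zeta$ unramified outside $S$, with $\zeta_v=\delta_{n+a}(u_v)$ above $S$.
\end{itemize}
\end{lemma}

\begin{proof}
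For $H'=K[Z']$ put $H'^\sharp=H'(W,W^*,\mu_{p^n})$ and
\[U(H')=H^1(\Gal(H'^\sharp/H'),W^*)\subset H^1(H',W^*).\]
Choose an $S$-refinement for which $\Gal(H'^\sharp/H')$ is as small as possible. Using a split prime of norm $\equiv1\pmod{p^n}$, choose a further one, with field $H''$, such that $p^n\mid[H'':H']$. Restriction $U(H')\to U(H'')$ is bijective, so corestriction kills $U(H'')$.

Let $Q$ be the set of primes of $H''$ above those primes $q$ of $F$ which split completely in $H''^\sharp$, with finitely many $q$ (including $S$) discarded. By Chebotarev, a class in $H^1(H'',W^*)$ which is trivial on $Q$ lies in $U(H'')$. In particular $\Sha^1(H'',W^*)$ has zero corestriction, which gives (a). Likewise the restrictions of the $z_v$ are orthogonal to $U(H'')$, so Lemma \ref{PT} gives a class as in (b), except that it may ramify above finitely many $q$. Refining the level at each of these $q$ introduces ramification of index $Nq-1\equiv0\pmod{p^n}$ and makes the class unramified there. This proves (b).

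In (c) the obstruction to lifting lies in $\Sha^2(H,A[p^a])$, so by (a) a lift exists after refinement. At finitely many primes it differs from the required local class by the image of a class with coefficients in $A[p^a]$. Correct it by (b), applied to a larger set $S$.
\end{proof}

\subsection{Nonvanishing of CM points}\label{CM}
Call $\Sigma\subset\Sigma_0$ \textbf{admissible} if $\#\Sigma+[F:\Q]$ is odd. Then there is a quaternion algebra $B_{/F}$ ramified exactly at $\Sigma$ and at all real places but a fixed one. Embed $K$ in $B$. For $U\subset\widehat B^\times$ open, containing $\widehat F^\times$ and compact modulo $\widehat F^\times$, let $X_U$ be the Shimura curve over $F$, with
\[X_U(\C)=B^\times\backslash\bigl((\C\setminus\mathbb R)\times\widehat B^\times\bigr)/U.\]
Put $\Pi_\Sigma=\varinjlim_U\Hom_F(\operatorname{Jac}X_U,A)\otimes\Q$. By means of the Hodge class, a nonzero element of $\Pi_\Sigma$ has a multiple which is a morphism $X_U\to A$, nonconstant on every geometric component. Moreover $\Pi_\Sigma\otimes_L\C$ is the finite part $\bigotimes'\pi_v^B$ of the Jacquet--Langlands transfer of $\pi$. Let $z$ be a fixed point of $K^\times$. The points $[z,h]$, $h\in\widehat B^\times$, are defined over $K^{\ab}$, and with a suitable normalization of the Artin map, $t\in\widehat K^\times$ sends $[z,h]$ to $[z,th]$. For all this see \cite[\S\S3.1--3.2]{YZZ}. Thus $f\mapsto f([z,1])$ is an $L[\widehat K^\times]$-linear map $\Pi_\Sigma\to A(K^{\ab})\otimes\Q$.

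Fix a prime $P\mid p$ of $F$.

\begin{lemma}\label{AO}
Suppose $P\notin\Sigma$. Let $s_1,\dots,s_r\in K_P^\times$ be distinct modulo $K^\times F_P^\times$, and let $f_1,\dots,f_r\in\Pi_\Sigma$. If $\sum_if_i([z,s_ig])=0$ in $A(K^{\ab})\otimes\Q$ for all $g\in\mathrm{SL}_2(F_P)\subset B_P^\times$, then every $f_i$ is zero.
\end{lemma}

\begin{proof}
We may assume that the $f_i$ are morphisms on one curve $X_U$, with $U$ a product of local groups. The point $x_i(g)=[z,s_ig]$ lies on a geometric component $X_i$ independent of $g$. We claim that the points $x(g)=(x_i(g))_i$ are Zariski dense in $\prod X_i$.

The Andr\'e--Oort conjecture holds for special points in a single Hecke orbit \cite{KY,UY}, so the Zariski closure is a finite union of special subvarieties. A proper special subvariety lies either in a locus where some $x_i$ is constant, or in one where some $(x_i,x_j)$, $i\ne j$, lies on a Hecke correspondence. This follows from Goursat's lemma, since $\Res_{F/\Q}(B^\times/F^\times)$ is $\Q$-simple and its automorphisms preserving the Shimura datum are inner. It suffices to show that each such condition confines $g$ to $K_P^\times$ times a compact set, for finitely many such sets cannot cover $\mathrm{SL}_2(F_P)$.

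This is clear for the first kind of condition, since the stabilizer of $z$ in $B^\times$ is $K^\times$. The second kind says that $g^{-1}s_i^{-1}bs_jg\in UhU$ for a fixed $h$ and some $b\in K^\times$. Then $b$ is bounded modulo the centre away from $P$. It is also bounded modulo the centre at $P$, because the ratio of the eigenvalues of $bs_j/s_i$ is bounded. Since $K^\times/F^\times$ is discrete in $\widehat K^\times/\widehat F^\times$, there are finitely many $b$ modulo $F^\times$. For each of them, $w=bs_j/s_i\in K_P^\times$ is noncentral, so $g\mapsto g^{-1}wg$ is a proper map $K_P^\times\backslash B_P^\times\to B_P^\times/F_P^\times$. This proves the claim.

All $x_i(g)$ are defined over a union of fields $K[Z]$ in which only $Z_P$ varies. Almost all primes inert in $K/F$ split completely in this union over $K$, so $A$ has finite torsion over it. Hence the morphism $\sum f_i:\prod X_i\to A$ takes finitely many values on a dense set. It is therefore constant, and every $f_i$ is zero.
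\end{proof}

Now fix a level $Z=Z_0$. For $m\geq1$ let $Z_m$ be obtained by intersecting $Z_P$ with $F_P^\times(1+P^m\OO_{K_P})$. Put
\[H_m=K[Z_m],\qquad G_m=\Gal(H_m/K),\qquad \Gamma=\varprojlim G_m\cong\Gamma_{\mathrm{tors}}\times\Z_p^d.\]
Let $Y_m\subset A(H_m)\otimes\Q$ be the span of the points $f([z,1])$, where $f\in\Pi_\Sigma$ is fixed by $Z_m$ and $\Sigma$ runs over the admissible sets not containing $P$. It is an $L[G_m]$-module. Write its annihilator as $(1-\theta_m)L[G_m]$, with $\theta_m$ idempotent, and put $Y=\bigcup Y_m$.

For $w\in\Sigma_0\setminus\{P\}$ the image of $K_w^\times$ in $\Gamma$ is finite; let $e_w\in\Q[\Gamma]$ be the average over it. For $\Sigma\subset\Sigma_0\setminus\{P\}$ put
\[e_\Sigma=\prod_{w\in\Sigma}e_w\prod_{w\in\Sigma_0\setminus(\Sigma\cup\{P\})}(1-e_w),\qquad e^-=\sum_{\Sigma\text{ admissible}}e_\Sigma.\]

\begin{proposition}\label{faithful}
We have $e^-Y=Y$. If $\mu\in(\OO\otimes\Z_p)[[\Gamma]]\otimes\Q$ annihilates $Y\otimes\Q_p$, then $e^-\mu=0$.
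\end{proposition}

\begin{proof}
Fix an admissible $\Sigma\not\ni P$, and restrict $\pi_v^B$ to $K_v^\times/F_v^\times$. If $v\in\Sigma$ we get the trivial character. If $v\in\Sigma_0\setminus\Sigma$ we get the sum of all the nontrivial characters, because $K_v^\times/F_v^\times$ acts simply transitively on $\mathbb P^1(F_v)$. If $v\notin\Sigma_0$ the restriction contains $C_c^\infty(K_v^\times/F_v^\times)$. This follows from the Kirillov model when $v$ splits, and from the induced model when it does not. Put $T^P=\bigoplus_{v\ne P}K_v^\times/Z_v$, and lift $e_\Sigma$ to $\Q[T^P]$ in the evident way. We conclude that $e_\Sigma$ acts as the identity, and $e_\Sigma L[T^P]$ acts faithfully, on the space $\Pi'_\Sigma$ of vectors fixed by all $Z_v$ with $v\ne P$. In particular $e^-Y=Y$.

Let $u\in L[\Gamma]$ with $e_\Sigma u\neq0$. Since $\widehat K^\times/K^\times\widehat F^\times\to\Gamma$ is onto, $u$ is the image of a sum $\sum s_iu_i$, with $u_i\in L[T^P]$ and the $s_i$ as in Lemma \ref{AO}. Some $e_\Sigma u_i$ is nonzero, so there is $f\in\Pi'_\Sigma$ with the $u_if$ not all zero. For $g\in\mathrm{SL}_2(F_P)$ we have $f([z,g])\in Y$ and
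\[u\cdot f([z,g])=\sum_i(u_if)([z,s_ig]).\]
By Lemma \ref{AO} this is nonzero for some $g$. So $e^-L[\Gamma]$ acts faithfully on $Y$, and this persists after tensoring with $\overline{\Q}_p$.

Monsky's theorem \cite[Lemma 2.2 and Theorem 2.6]{Mo} has the following consequence. Given a nonzero element of the Iwasawa algebra of $\Z_p^d$ over a $p$-adic ring of integers, there are finitely many $\gamma_i\ne1$ in $\Z_p^d$ such that every finite order character annihilating it is trivial on some $\gamma_i$. Suppose $e^-\mu\ne0$. Choose a primitive idempotent $e$ of $e^-(L\otimes\overline{\Q}_p)[\Gamma_{\mathrm{tors}}]$ with $e\mu\neq0$, and apply this to $e\mu$. The nonzero group ring element $e\prod(\gamma_i-1)$ then annihilates $Y\otimes\overline{\Q}_p$, a contradiction.
\end{proof}

Let $\cM=\varinjlim(\OO\otimes\Z_{(p)})[G_m]$, where the transition maps send a group element to the sum of its preimages.

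\begin{corollary}\label{dense}
Let $x\in\cM$ satisfy $e^-x=x$, and let $j\geq1$. For large $m$ there is $\varepsilon\in\OO[G_m]$ with $\theta_m\varepsilon=\varepsilon$ and $\varepsilon\equiv x\pmod{p^j}$.
\end{corollary}

\begin{proof}
Let $\cM^-\subset\cM$ be the part fixed by $e^-$. Let $\cM'\subset\cM^-$ be the increasing union, over $m$, of the parts of $(\OO\otimes\Z_{(p)})[G_m]$ fixed by $\theta_m$. The quotient $\cM^-/\cM'$ is torsion-free. If it is not $p$-divisible, it has a nonzero homomorphism to $\Z_p$. Composing with an integer multiple of $e^-$ gives a homomorphism $\cM\to\Z_p$. Any such homomorphism sends $x$ to $\Tr_{L/\Q}$ of the coefficient of $1$ in $\mu x$, for a unique $\mu\in(\OO\otimes\Z_p)[[\Gamma]]\otimes\Q$. Here $\mu=e^-\mu\neq0$, and $\theta_m$ kills the image of $\mu$ at level $m$ for every $m$. This contradicts Proposition \ref{faithful}.

Hence $\cM^-=\cM'+p^j\cM^-$. Finally, clear denominators with an integer $\equiv1\pmod{p^j}$.
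\end{proof}

\subsection{A uniform Chebotarev lemma}
Let $\rho$ be the representation of $\g_F$ on $V=V_pA$. Then $V\otimes\overline{\Q}_p$ is a sum of irreducible two-dimensional representations $V_\iota$, indexed by the embeddings $\iota$ of $L$, with cyclotomic determinant. Since $\Sigma_0\ne\emptyset$, the image of $\g_F$ in $\mathrm{GL}(V_\iota)$ contains a nontrivial unipotent element, so its Zariski closure contains $\mathrm{SL}_2$. Hence $\g_{K^{\ab}}$ spans $\End(V_\iota)$. In a basis in which $\tau=\operatorname{diag}(1,-1)$, we deduce:
\begin{equation}\label{offdiag}
\text{the operators $\sigma-\tau\sigma\tau$, $\sigma\in\g_{K^{\ab}}$, span the off-diagonal matrices.}
\end{equation}

\begin{lemma}\label{cheb}
There is an integer $c$, depending only on $\rho(\g_K)$ and $\rho(\tau)$, such that $p^c$ kills $A(K^{\ab})[p^\infty]$ and the following holds. Let $H=K[Z]$ for some level $Z$. Let $A'_{/K}$ be an abelian variety which over $H$ is isogenous to a factor of a power of $A$, and let $W=A'[p^n]$. Let $\Omega$ be the absolute Galois group of $H(A[p^M],\mu_{p^M})$, with $M$ so large that $\Omega$ acts trivially on $W$. If $\kappa\in H^1(K,W)$ satisfies $\kappa((\tau g)^2)=0$ for all $g\in\Omega$, then $p^c\kappa=0$.
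\end{lemma}

\begin{proof}
The image of $\Q_p[\g_{K^{\ab}}]$ in $\End(V)$ is semisimple. By \eqref{offdiag} the operators $\sigma-\tau\sigma\tau$ have no common kernel, so they generate the unit left ideal. This gives an identity
\[p^{c_1}=\sum_ir_i(\sigma_i-\tau\sigma_i\tau)\qquad(\sigma_i\in\g_{K^{\ab}},\ r_i\in\Z_p[\g_{K^{\ab}}])\]
on $V$, and therefore on every $W$ as in the statement. It shows that $p^{c_1}$ kills $A(K^{\ab})[p^\infty]$.

The group $\Omega$ is normal in $\g_F$. On it $\kappa$ is a $\g_K$-equivariant homomorphism with $\kappa(\tau g\tau)=-\kappa(g)$. Applying this to $\sigma g\sigma^{-1}$ gives $\tau\sigma\tau\,\kappa(g)=\sigma\,\kappa(g)$. So $p^{c_1}\kappa$ vanishes on $\Omega$ and lies in $H^1(\g_K/\Omega,W)$.

By Bogomolov \cite{Bo}, some $\sigma\in\g_K$ acts on $V$ as a scalar $u\in\Z_p^\times$ of infinite order. The element $\sigma\tau\sigma\tau$ is trivial on $H$, is central in $\g_K/\Omega$, and acts on $W$ as $u^2$. Hence $u^2-1$ kills $H^1(\g_K/\Omega,W)$.
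\end{proof}

\subsection{Kolyvagin classes}\label{Kol}
Fix $m$ and drop it from the notation $H_m,G_m,Z_m,\theta_m$. Put $R=\OO[G]$ and $\bA=\Res_{H/K}A$, so that $R$ acts on $\bA$ and $H^1(K,\bA)=H^1(H,A)$. The classes split by $K^{\ab}$ form an $R$-submodule. Our goal is the following statement, in which it is essential that $c$ does not depend on $H$.

\begin{proposition}\label{sha}
Let $\varepsilon\in R$ satisfy $\theta\varepsilon=\varepsilon$, and let $\cA=\varepsilon\bA$. Then the image of $p^{2c}\,\Sha(K,\cA)[p^\infty]$ in $H^1(K,\bA)$ is split by $K^{\ab}$.
\end{proposition}

Fix a nonzero integer multiple $\ee\in R$ of $\theta$. As a $\g_H$-module, $\bT=T_p\bA$ is a product of copies of $T_pA$ indexed by $G$. Let $J$ be the $R$-linear involution of $\bT$ which acts as $\tau$ on each copy. Let $M$ be a large integer and $\Omega$ as in Lemma \ref{cheb}. In this subsection $C$ denotes a constant \emph{independent of $M$}, which may increase from line to line.

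Since $L[G]$ is a product of fields, some $y\in Y_m$ has annihilator $(1-\theta)L[G]$. After scaling, $y$ is a finite sum of points $f([z,1])$ with each $f$ a morphism. A \textbf{Kolyvagin prime} is a prime $\ell$ of $F$, outside a fixed finite set depending on $y$, which has a Frobenius element $\phi=\tau g$ with $g\in\Omega$. Such an $\ell$ is inert in $K$. We have $p^M\mid N\ell+1$, and $a_\ell\in p^M\OO$ because $\phi^2-a_\ell\phi+N\ell=0$ on $V$. For squarefree products $\n$ of Kolyvagin primes, the CM points of conductor increased by $\n$ give points $y_\n\in A(K[Z(\n)])$ with $y_1=y$ and
\begin{equation}\label{ES}
\Tr_{K[Z(\n\ell)]/K[Z(\n)]}\,y_{\n\ell}=a_\ell y_\n,\qquad y_{\n\ell}\equiv\mathrm{Frob}_\ell\,y_\n
\end{equation}
modulo every prime above $\ell$ \cite[\S4]{Ne}. These relations are linear, so they hold for our sum over several Shimura curves. Fix a generator $\sigma_\ell$ of $Z/Z(\ell)$.

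\begin{lemma}\label{classes}
There are an integer $t\neq0$, independent of $M$, and classes $\kappa_\n\in H^1(K,\bA[p^M])$ such that:
\begin{itemize}
\item[(K1)] $\kappa_1=t\,\delta_M(y)$.
\item[(K2)] The image $d_\n$ of $\kappa_\n$ in $H^1(K,\bA)$ is split by $K^{\ab}$ and is supported on the primes dividing $\n$.
\item[(K3)] Let $\ell\nmid\n$, let $\phi\in\tau\Omega$ be a Frobenius element at a prime of $\overline K$ above $\ell$, and let $i$ be an inertia element at that prime lifting $\sigma_\ell$. Then $\kappa_{\n\ell}(i)=J\kappa_\n(\phi^2)$.
\end{itemize}
\end{lemma}

\begin{proof}
This is Kolyvagin's construction. Put $D_\ell=\sum_{s=1}^{N\ell}s\sigma_\ell^s$, $D_\n=\prod_{\ell\mid\n}D_\ell$ and $y'_\n=D_\n y_\n$. We have $(\sigma_\ell-1)D_\ell=N\ell+1-\Tr$. So by \eqref{ES}, for each $g\in\g_H$ there is $z_g\in A(K[Z(\n)])$ with $p^Mz_g=(g-1)y'_\n$. The point $p^cz_g$ is independent of choices and is a cocycle in $g$. Let $t$ be $p^c$ times the product of the orders of the component groups of $A_{/H}$. Choose $Q_\n$ with $p^MQ_\n=y'_\n$, and define
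\[\kappa_\n(g)=t\bigl((g-1)Q_\n-z_g\bigr)\in A[p^M].\]
This is a class in $H^1(H,A[p^M])=H^1(K,\bA[p^M])$, and (K1) is clear. The class $d_\n$ is split by $K[Z(\n)]$, which is unramified over $H$ outside $\n$. Unramified local classes of $A$ are killed by the order of the component group \cite[Prop. I.3.8]{Mi}. This gives (K2).

For (K3), reduce modulo the given prime. By \eqref{ES},
\[\kappa_{\n\ell}(i)\equiv-tz_i\equiv t\bigl(a_\ell-(N\ell+1)\phi\bigr)Q_\n.\]
The element $\phi^2$ fixes $K[Z(\n)]$, and hence fixes $(N\ell+1)Q_\n$. Therefore
\[\phi\,\kappa_{\n\ell}(i)\equiv t(a_\ell\phi-N\ell-1)Q_\n\equiv t(\phi^2-1)Q_\n=\kappa_\n(\phi^2).\]
Reduction is injective on $A[p^M]$, where $\phi$ acts as $\tau$. The same calculation applies to each $G$-conjugate of the classes, which gives (K3) in every coordinate.
\end{proof}

For each field factor $\alpha$ of $R\otimes\Q_p$, let $\OO_\alpha$ be its ring of integers. Let $T_\alpha$ be the $\OO_\alpha$-lattice, of rank two, generated by the $\alpha$-component of $\bT$. The maps $\bT\to\bigoplus T_\alpha$ and $R\otimes\Z_p\to\prod\OO_\alpha$ are injective with finite cokernel. From now on $\alpha$ runs only over the factors on which $\theta=1$. An element of $T_\alpha/p^M$ or $\OO_\alpha/p^M$ has \textbf{bounded valuation} if it is nonzero modulo $p^C$.

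Given a Kolyvagin prime $\ell_0$, define homomorphisms $a,b:\Omega\to\bT/p^M$ by
\[a(g)=\kappa_1((\tau g)^2),\qquad b(g)=\kappa_{\ell_0}((\tau g)^2),\]
and put $q_\alpha(g)=\det(a_\alpha(g),b_\alpha(g))\in\OO_\alpha/p^M$.

\begin{lemma}\label{choose}
For all large $M$ there is a Kolyvagin prime $\ell_0$, with Frobenius element $\tau g_0$, such that every $a_\alpha(g_0)$ has bounded valuation. Moreover all the $q_\alpha$ have bounded valuation on an open set $\Omega^+\subset\Omega$ of Haar measure $>1/2$.
\end{lemma}

\begin{proof}
We begin with an observation. Let $f:\Omega\to\OO_\alpha/p^M$ be a homomorphism or a quadratic form in homomorphisms, with $f(g_1)\not\equiv0\pmod{p^C}$. Then $f(gg_1^s)$ is a polynomial in $s\in\Z$ of degree one or two with leading coefficient $f(g_1)$. For $C<C'\leq M$, it therefore vanishes modulo $p^{C'}$ for a proportion at most $2p^{-(C'-C)/2}$ of the $s$. Consequently, if each of a fixed number of such functions has bounded valuation somewhere, then they all have bounded valuation on a common open set of measure $>1/2$.

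Let $e_\alpha\in R\otimes\Z_p$ be a fixed nonzero multiple of the idempotent of $\alpha$, with $e_\alpha T_\alpha\subset\bT$. Suppose $a_\alpha$ vanishes identically modulo $p^s$, with $s\le M$. Lemma \ref{cheb} gives $p^{M-s+c}e_\alpha\kappa_1=0$, so $te_\alpha y$ is divisible by $p^{s-c}$ in $A(H)\otimes\Z_p$ modulo torsion. Since $e_\alpha y$ is not torsion, $s$ is bounded. The observation and Chebotarev's theorem now provide $\ell_0$.

Let $\phi=\tau g_0$ and $i$ be as in (K3) for $\ell_0$, so that $\kappa_{\ell_0}(i)=Ja(g_0)$. Since $\kappa_{\ell_0}$ is a homomorphism on $\Omega$ and is tamely ramified,
\[\kappa_{\ell_0}(\tau i\tau)=\kappa_{\ell_0}(\phi i\phi^{-1})=N\ell_0\cdot\kappa_{\ell_0}(i)=-Ja(g_0).\]
For $\sigma\in\g_{K^{\ab}}$ put $g_\sigma=\sigma i\sigma^{-1}\in\Omega$. Then $a(g_\sigma)=0$, as $\kappa_1$ is unramified at $\ell_0$, while $b(g_\sigma)=(\sigma-J\sigma J)Ja(g_0)$. Writing $x=a_\alpha(g_0)$, we get
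\[q_\alpha(g_0g_\sigma)-q_\alpha(g_0)=\det\bigl(x,(\sigma-J\sigma J)Jx\bigr).\]
Let $x_+,x_-$ be coordinates diagonalizing $J$. By \eqref{offdiag}, as $\sigma$ runs over a fixed finite set, the quadratic forms on the right span $x_+^2$ and $x_-^2$. So one of them has bounded valuation at $x$, and hence $q_\alpha$ has bounded valuation somewhere. Apply the observation again.
\end{proof}

Let $\cL$ be the set of Kolyvagin primes $\ell\ne\ell_0$ having a Frobenius element in $\tau\Omega^+$, with any finitely many primes discarded. We regard these as primes of $K$.

\begin{lemma}\label{Lprop}
\textup{(a)} For $W$ as in Lemma \ref{cheb}, a class in $H^1(K,W)$ which is trivial at all primes of $\cL$ is killed by $p^c$.

\textup{(b)} If $x\in H^1(K,\bA)[p^M]$ is supported on $\cL$, then $p^C\ee x$ is split by $K^{\ab}$.
\end{lemma}

\begin{proof}
(a) By Chebotarev, the homomorphism $g\mapsto\kappa((\tau g)^2)$ vanishes on $\Omega^+$. Its kernel has measure $>1/2$, so it is all of $\Omega$, and Lemma \ref{cheb} applies.

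(b) Let $\ell\in\cL$ have Frobenius element $\tau g$ with $g\in\Omega^+$. Evaluation at $i$ identifies $H^1(K_\ell,\bA)[p^M]$ with $\bT/p^M$. By (K3), $d_\ell$ and $d_{\ell\ell_0}$ go to $Ja(g)$ and $Jb(g)$. As the $q_\alpha(g)$ have bounded valuation,
\begin{equation}\label{span}
R\,Ja(g)+R\,Jb(g)\supset p^C\ee(\bT/p^M).
\end{equation}
So, modulo classes split by $K^{\ab}$, the class $p^C\ee x$ is supported at $\ell_0$ alone. Let $\mathcal S\subset H^1(K,\bA[p^M])$ be the group of classes satisfying the Kummer condition away from $\ell_0$. It remains to show that
\[p^C\ee\mathcal S\subset\mathcal S_0:=\ee R\kappa_1+\ee R\kappa_{\ell_0}.\]

Since $L$ is totally real of degree $\dim A$, there is an $\OO$-linear polarization of $A$. It induces local Tate pairings on the groups $H^1(K_v,\bA[p^M])$, with kernels killed by $p^C$, for which Kummer classes are mutually orthogonal. The adjoint involution on $R$ inverts $G$ and fixes $\ee$, because $L$ is totally real.

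Let $r$ be the rank of $\ee R$. The group $\ee H^1(K_{\ell_0},\bA[p^M])\cong\ee(\bT/p^M)^2$ has order at most $p^{4rM}$, and the pairing restricted to it has kernel of order at most $p^C$. By reciprocity, the localization of $\ee\mathcal S$ is isotropic in it, so has order at most $p^{2rM+C}$. On the other hand, at $\ell_0$ the class $\kappa_1$ is unramified with value $a(g_0)$ on Frobenius, and $\kappa_{\ell_0}$ has value $Ja(g_0)$ on inertia. So the localization of $\mathcal S_0$ has order at least $p^{2rM-C}$. Thus for $\kappa\in\ee\mathcal S$, the class $p^C\kappa$ is congruent modulo $\mathcal S_0$ to some $\kappa'\in\ee\mathcal S$ which is trivial at $\ell_0$.

For $\ell\in\cL$, reciprocity shows that $\kappa'$ is orthogonal at $\ell$ to $R\kappa_\ell+R\kappa_{\ell\ell_0}$. It is also orthogonal to the unramified classes there. By \eqref{span} it is orthogonal to $p^C\ee H^1(K_\ell,\bA[p^M])$. Since $\ee$ acts on $\kappa'$ as a fixed nonzero integer, $p^C\kappa'$ is trivial at every $\ell\in\cL$. By (a), $p^{C+c}\kappa'=0$.
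\end{proof}

\begin{proof}[Proof of Proposition \ref{sha}]
The element $\ee$ acts on $\cA$ as a nonzero integer. By Lemma \ref{Lprop}(b) we may therefore fix $C$ such that, for all large $M$ and all $x\in H^1(K,\cA)[p^M]$ supported on $\cL$, the image of $p^Cx$ in $H^1(K,\bA)$ is split by $K^{\ab}$. For large $M$, Lemma \ref{Lprop}(a) applies to $\cA^\vee[p^C]$. In particular $p^c$ kills $\Sha^1(K,\cA^\vee[p^C])$, and hence kills $\Sha^2(K,\cA[p^C])$.

Let $\xi\in\Sha(K,\cA)[p^j]$. The obstruction to dividing $\xi$ by $p^C$ lies in this last group, so $p^c\xi=p^Cx_0$ for some $x_0\in H^1(K,\cA)$. Let $S$ be a finite set containing the support of $x_0$, the primes above $p$ and the bad primes of $\cA$. For $v\in S$ the localization of $x_0$ is killed by $p^C$, so it lifts to some $z_v\in H^1(K_v,\cA[p^C])$.

Take $M\geq j+C$ large and $\cL$ disjoint from $S$. By Lemmas \ref{Lprop}(a) and \ref{PT}, there is $z\in H^1(K,\cA[p^C])$, unramified outside $S\cup\cL$, with localizations $p^cz_v$ on $S$. Let $x$ be $p^cx_0$ minus the image of $z$. Then $x$ is supported on $\cL$ and is killed by $p^M$, and $p^Cx=p^{2c}\xi$.
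\end{proof}

\subsection{A splitting criterion}
The next lemma lets us change sign at no cost modulo a power of $p$. Its proof is the familiar amplification by iterated majorities of three.

\begin{lemma}\label{maj}
Let $\Delta$ be a product of $3^a$ finite abelian $p$-groups, each of order $>2$, and let $N$ be the sum of its elements. There is $x\in\Z_{(p)}[\Delta]$ with $x\equiv N\pmod{2p^{a+1}}$ which is annihilated by every character that is nontrivial on an even number of the factors.
\end{lemma}

\begin{proof}
For $a=0$ take $x=N-\#\Delta$. For the inductive step, divide the factors into three equal blocks, with elements $x_i\equiv N_i\pmod{2p^{a}}$, and put
\[x=\tfrac12\,(x_1N_2N_3+N_1x_2N_3+N_1N_2x_3-x_1x_2x_3).\]
Each term is annihilated by the characters in question. On expanding in the differences $x_i-N_i$ the linear terms cancel, so $x\equiv N_1N_2N_3\pmod{2p^{2a}}$.
\end{proof}

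\begin{theorem}\label{crit}
Let $H=K[Z]$, and let $\tilde\xi\in H^1(H,A[p^n])$ be connected at every finite place. Let $P\mid p$ be a prime of $F$, and let $\Sigma_1\subset\Sigma_0\setminus\{P\}$ be a set of primes $w$ with $Z_w=K_w^\times$. Suppose that $\tilde\xi$ is trivial at all places above $\Sigma_1\cup\{P\}$, and that one of the following holds.
\begin{itemize}
\item[(a)] $\Sigma_1=\Sigma_0$, and this set is admissible.
\item[(b)] $\#\Sigma_1\geq3^{2n+2c}$; for each $w\in\Sigma_1$ the group $K_w^\times/F_w^\times$ has a quotient of $p$-power order $>2$; and $\Sigma_0\setminus(\Sigma_1\cup\{P\})$ contains at most one prime $w_1$, for which $[K_{w_1}^\times:Z_{w_1}]$ divides $p^n$.
\end{itemize}
Then the image $\xi\in H^1(H,A)$ of $\tilde\xi$ is split by $K^{\ab}$.
\end{theorem}

\begin{proof}
Put $j=n+2c$. By Lemma \ref{approx}(c), after refining $Z$ away from $\Sigma_0$, we may assume that $\tilde\xi$ lifts along $p^{2c}$ to a class $\zeta\in H^1(H,A[p^j])$ with $\zeta_v=\delta_j(u_v)$ at every finite place. Here $u_v\in A^0(H_v)$, and $u_v=0$ above $\Sigma_1\cup\{P\}$.

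We claim that there is a level $Z'\subset Z$, differing from $Z$ only on $\Sigma_1$, with the following property. In the notation of \S\ref{CM} for the base level $Z'$, there is $x\in\Z_{(p)}[G_0]$ with $e^-x=x$ and $x\equiv N\pmod{p^j}$, where $N$ is the sum of the elements of $\Delta=\Gal(K[Z']/H)$.

In case (a), take $Z'=Z$ and $x=1$, since then $e^-=1$. In case (b), shrink $Z_w$ at $3^{2n+2c}$ primes of $\Sigma_1$ so that $\Delta$ is as in Lemma \ref{maj}, and let $x_1$ be the element given there. A character takes the value $1$ on $e^-$ exactly when the set of $w\in\Sigma_0\setminus\{P\}$ at which it is locally trivial is admissible. This depends only on its value on $e_{w_1}$ and on the parity of the number of factors of $\Delta$ on which it is nontrivial. (Put $e_{w_1}=1$ if there is no $w_1$.) So for one choice of $e\in\{e_{w_1},1-e_{w_1}\}$, the element
\[x=(1-e)N+ex_1=N+e(x_1-N)\]
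is fixed by $e^-$. As $p^ne$ is integral, $x\equiv N\pmod{p^j}$. This proves the claim.

Corollary \ref{dense} now gives $m$ and $\varepsilon=\theta_m\varepsilon\in\OO[G_m]$ with
\[\varepsilon\equiv\Tr_{H_m/H}\pmod{p^j}.\]
Let $\bA=\Res_{H_m/K}A$, and consider its abelian subvarieties $\bA_0=\Res_{H/K}A$ and $\cA=\varepsilon\bA$. The trace maps $\bA[p^j]$ onto $\bA_0[p^j]$ and agrees on $\bA[p^j]$ with $\varepsilon$. Hence $\bA_0[p^j]\subset\cA[p^j]$. So $\zeta\in H^1(K,\bA_0[p^j])$ has an image $\xi'\in H^1(K,\cA)$.

We show that $\xi'$ is locally trivial. The extension $H_m/H$ is unramified outside $\Sigma_1\cup\{P\}$. By Lang's theorem and Hensel's lemma, points of $A^0$ are traces from any unramified extension. So every $u_v$ is a local trace from $H_m$. This means that at each prime $v$ of $K$ there is $u\in\bA(K_v)$ with
\[\zeta_v=\Tr_*\delta_j(u)=\varepsilon_*\delta_j(u)=\delta_j(\varepsilon u)\quad\text{in }H^1(K_v,\cA[p^j]).\]
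Thus $\xi'\in\Sha(K,\cA)$. The image of $p^{2c}\xi'$ in $H^1(K,\bA)=H^1(H_m,A)$ is the restriction of $\xi$, and Proposition \ref{sha} completes the proof.
\end{proof}

\section{Proofs of Theorems \ref{T1}, \ref{T2} and \ref{T3}}

Let $k$, $A$, $v_0$ and $X$ be as in Theorem \ref{T2}. The classes split by $(k^{\ab})^{\ab}$ form a group, so we may assume that the class $\xi$ of $X$ has order $p^a>1$. Fix a lift $\tilde\xi\in H^1(k,A[p^a])$. Let $S$ be a finite set of finite places of $k$ containing those above $p$, those of bad reduction, and those in the support of $\xi$.

\subsection{Local splitting fields}
Let $E'/E$ be a quadratic extension of local fields, with character $\omega$. A \textbf{ring class extension} of $E'/E$ is an abelian extension of $E'$ cut out by characters of $E'^\times/E^\times$. Suppose $\g_E$ acts on a torsion group $W$ through $\omega$. A cocycle $z$ with values in $W$ satisfies $z(\sigma^2)=0$ for all $\sigma\notin\g_{E'}$, and these elements $\sigma^2$ generate the image of the transfer. Therefore:
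\begin{equation}\label{dihedral}
\text{the homomorphism $z|_{\g_{E'}}$ cuts out a ring class extension of $E'/E$.}
\end{equation}

\begin{lemma}\label{local}
For $v\in S\setminus\{v_0\}$ there are a finite abelian extension $E_v/k_v$ whose Galois group has cyclic $2$-part, a character $\omega_v$ of $\g_{k_v}$ of order at most $2$, and a finite extension $\cE_v/E_v$ splitting $\xi$, such that either
\begin{itemize}
\item[(i)] $\omega_v=1$ and $\cE_v/E_v$ is abelian; or
\item[(ii)] $\omega_v$ is ramified, $E_v/k_v$ is unramified, $\pi_v$ is a principal series, and $\cE_v$ is a ring class extension of $E_v(\omega_v)/E_v$.
\end{itemize}
\end{lemma}

\begin{proof}
Suppose $v\nmid p$, and let $\varpi$ be a uniformizer. The field $k_v^{\mathrm{unr}}(\varpi^{1/p^\infty})$ has absolute Galois group of order prime to $p$. So $k_v^{\mathrm{unr}}(\varpi^{1/p^s})$ splits $\xi$ for some $s$. This field is abelian over the unramified extension $E_v=k_v(\mu_{p^s})$, and (i) holds.

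Suppose $v\mid p$. Let $D$ be the largest quotient of $A[p^\infty]$ by a divisible $\g_{k_v}$-submodule on which inertia acts through a finite group. We use the theorem of Coates and Greenberg \cite[Prop. 4.3]{CG}: over a deeply ramified extension, the Kummer classes in $H^1(\,\cdot\,,A[p^\infty])$ are exactly those with trivial image in $H^1(\,\cdot\,,D)$. Any algebraic extension containing a ramified $\Z_p$-extension of a finite extension of $k_v$ is deeply ramified.

Put $E_v=k_v(D[p^a])$. The image of $\tilde\xi$ in $H^1(E_v,D[p^a])$ is a homomorphism, so $E_v^{\ab}$ splits $\xi$. Thus (i) holds whenever $E_v/k_v$ is cyclic. This is so if $D$ is unramified, as it is when $A$ is semistable at $v$. Otherwise $A$ is an elliptic curve and $D\cong\Q_p/\Z_p$. Then $E_v/k_v$ is still cyclic if $p$ is odd, or if the reduction is potentially multiplicative.

There remains the case where $p=2$ and the reduction is additive and potentially ordinary. An ordinary elliptic curve in characteristic $2$ has automorphism group $\{\pm1\}$. So $A$ is the twist of a curve with good reduction by a ramified quadratic character $\omega_v$, and $\pi_v$ is a principal series. Redefine $E_v$ to be an unramified extension whose Galois group acts on $D[2^a]$ through $\omega_v$. The maximal ring class extension of $E_v(\omega_v)/E_v$ is deeply ramified, so by \eqref{dihedral} it splits $\xi$. This gives (ii).
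\end{proof}

Now consider $v_0$. The field $L$ acts on the rational character group of the toric part of the potential reduction. That group therefore has dimension one over $L$, so the potential reduction is purely toric. As $L$ is totally real, $\g_{k_{v_0}}$ acts on the character group through a character $\eta$ of order at most $2$. Let $k_\eta/k_{v_0}$ be the extension it cuts out. Then $A$ is the quotient of a torus split by $k_\eta$ by a lattice $\Lambda$ on which Galois acts through $\eta$. The boundary map
\[H^1(E,A)\to H^2(E,\Lambda)=H^1(E,\Lambda\otimes\Q/\Z)\]
is defined for every finite $E/k_{v_0}$, and is injective if $E\supset k_\eta$ (compare \cite{Ge}). So the image of $\xi$ cuts out an abelian $p$-extension $\cE_{v_0}/k_\eta$ which splits $\xi$. If $\eta\neq1$, then by \eqref{dihedral} it is a ring class extension of $k_\eta/k_{v_0}$. We distinguish three cases.
\begin{itemize}
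\item[(I)] $v_0\nmid p$ and $\cE_{v_0}/k_{v_0}$ is abelian.
\item[(II)] We are not in case (I), and $\eta\ne1$.
\item[(III)] We are not in case (I), and $\eta=1$. Then $v_0\mid p$.
\end{itemize}
In case (II), $k_\eta^\times/k_{v_0}^\times$ has a quotient of $p$-power order $>2$. This is clear if $v_0\mid p$. Otherwise $\cE_{v_0}/k_{v_0}$ is Galois and nonabelian, so $[\cE_{v_0}:k_\eta]>2$.

For $v\in S$, the image of $\tilde\xi$ in $H^1(\cE_v,A[p^\infty])$ lies in $A(\cE_v)\otimes\Q_p/\Z_p$. This group is a quotient of $A^0(\cE_v)\otimes\Q_p/\Z_p$, and it vanishes if $v\nmid p$. We may therefore fix $n\geq a$, with $p^n\geq[\cE_{v_0}:k_\eta]$, such that $\tilde\xi$, now viewed in $H^1(k,A[p^n])$, satisfies:
\begin{equation}\label{conn}
\text{for $v\in S$, $\tilde\xi$ is connected over $\cE_v$, and trivial over $\cE_v$ if $v\nmid p$.}
\end{equation}
Outside $S$ it is unramified. Note that $n$ has been fixed before the choice of $K$.

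\subsection{Conditions on the CM field}
We seek a CM field $K$, abelian over $k$, whose maximal totally real subfield $F$ satisfies the following conditions.
\begin{itemize}
\item[(C1)] Let $w$ be a prime of $F$ above $v\in S\setminus\{v_0\}$. Then $F_w=E_v$. If $\omega_v=1$ then $w$ splits in $K$, and otherwise $K_w=E_v(\omega_v)$.
\item[(C2)] No prime $w$ of $F$ above $v_0$ splits in $K$. In cases (I) and (III), $K_w\supset\cE_{v_0}$. In case (II), $F_w=k_{v_0}$ and $K_w=k_\eta$.
\item[(C3)] In case (I), $[F:\Q]$ is even and $F$ has an odd number of primes above $v_0$. In cases (II) and (III), $F$ has at least $3^{2n+2c}+2$ primes above $v_0$.
\item[(C4)] $F$ has at least two primes above $p$.
\end{itemize}
Here $c$ is the constant of Lemma \ref{cheb} for $K$. These conditions imply the hypotheses of \S2, with $\Sigma_0$ the set of primes of $F$ above $v_0$.

We use the Grunwald--Wang theorem \cite[Ch. X]{AT} in the following form. There is $b\in k^\times$ with this property. Characters $\chi_v$ of $k_v^\times$ of order dividing $m$, given at finitely many places, are the components of a global character of order dividing $2m$. The order can be taken to divide $m$ if $8\nmid m$, or if $\chi_v(b)^{m/2}=1$ for each given $v\mid2$.

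For each power $m$ of $2$, fix a character $\psi_m$ of $k_{v_0}^\times$ of exact order $m$ as follows. If $v_0\nmid2$, take it unramified. If $v_0\mid2$, take it trivial on $b$; this is possible because the pro-$2$ completion of $k_{v_0}^\times$ surjects onto $\Z_2^2$.

\begin{lemma}\label{field}
There is a field $K$ satisfying \textup{(C1)--(C4)}.
\end{lemma}

\begin{proof}
We take $K=F'\cdot k(\chi)$. Here $F'/k$ is totally real and abelian, with completion $E_v$ at each $v\in S\setminus\{v_0\}$. The character $\chi$ has $2$-power order, is nontrivial at every real place, and has component $\omega_v$ at each $v\in S\setminus\{v_0\}$. Any such $K$ is CM: complex conjugation is the element which is trivial on $F'$ and has $\chi=-1$. If $\omega_v=1$, this element is not in the decomposition group at $v$. If $\omega_v\neq1$, it is in the inertia group, since $E_v$ is then unramified. So (C1) holds. It remains to make the choices at $v_0$; all those below are permitted by the Grunwald--Wang theorem.

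\emph{Case} (I). Take $F'=F''\cdot k(\chi_1)$. The field $F''$ is abelian of odd degree over $k$. Its completions on $S$ are the odd parts of the $E_v$ and of $\cE_{v_0}$, and it contains a cubic extension in which all of $S$ splits. This gives (C4). The character $\chi_1$ has order $m_1$, a large power of $2$, and is trivial at the real places. It cuts out the cyclic $2$-part of $E_v$ at each $v\in S\setminus\{v_0\}$, and equals $\psi_{m_1}$ at $v_0$.

If $v_0\nmid2$, let $\chi$ have order $m$, the $2$-part of $Nv_0-1$, with $\chi_{v_0}$ of order $m$ on the units. If $v_0\mid2$, then $p$ is odd and the $2$-part of $\cE_{v_0}$ is $k_\eta$. In this case let $\chi$ have order $m=2$, with $\chi_{v_0}\notin\langle\psi_{m_1}\rangle$ and $\eta\in\langle\psi_{m_1},\chi_{v_0}\rangle$.

In both situations the completion of $K$ above $v_0$ contains $\cE_{v_0}$, and $(\chi_1,\chi)$ maps the decomposition group at $v_0$ onto $\mu_{m_1}\times\mu_m$. So this decomposition group has odd index in $\Gal(K/k)$ and contains complex conjugation. As $F\supset k(\chi_1)$, we get (C2) and (C3).

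\emph{Case} (II). Let $v_0$ split completely in $F'$, and take $\chi$ quadratic with $\chi_{v_0}=\eta$. Then (C2) holds.

\emph{Case} (III). Let $F'$ have completion $\cE_{v_0}$ at $v_0$. Let $m$ be twice the $2$-part of $[F':k]$, and take $\chi$ of order $m$ with $\chi_{v_0}=\psi_m$. Choose $g$ in the decomposition group at $v_0$ with $\chi(g)$ of order $m$. Then $g^{[F':k]}$ is complex conjugation, so (C2) holds.

In cases (II) and (III) we finally adjoin many totally real quadratic extensions of $k$ in which all of $S$ splits. We choose each to be ramified at a prime which is unramified in the field constructed so far and in $k(A[p^\infty])$. This changes neither the completions on $S$ nor the group $\rho(\g_K)$. Hence it does not change $c$, and we obtain (C3) and (C4).
\end{proof}

\subsection{Proof of Theorem \ref{T2}: conclusion}
Let $K$ be given by Lemma \ref{field}. Since $K^{\ab}\subset(k^{\ab})^{\ab}$, it suffices to show that $K^{\ab}$ splits $\xi$. Let $S_F$ be the set of primes of $F$ above $S$, and choose a level $Z$ with $Z_w=K_w^\times$ for all $w\in\Sigma_0$. By Lemma \ref{approx}(b), after an $S_F$-refinement we can write
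\[\tilde\xi=\sum_{w\in S_F}\tilde\xi^{(w)}\quad\text{in }H^1(K[Z],A[p^n]),\]
where $\tilde\xi^{(w)}$ agrees with $\tilde\xi$ above $w$, is trivial above $S_F\setminus\{w\}$, and is unramified elsewhere. (Construct all the terms but one by the lemma, and the last by subtraction.) It suffices to treat one term. Fix $w$, lying above $v\in S$.

We shrink $Z$ so that the completions of $K[Z]$ above $w$ contain $\cE_v$. If $v=v_0$ and we are in case (I) or (III), there is nothing to do. Otherwise, by (C1) and (C2), $\cE_v$ is cut out by finitely many finite order characters $\psi$ of $K_w^\times/F_w^\times$; when $w$ splits, this group is $F_w^\times$. Write $\psi(x)=\psi'(x/\bar x)$, with $\psi'$ a finite order character of $K_w^\times$. By Grunwald--Wang, extend $\psi'$ to a finite order id\`ele class character $\Psi$ of $K$ which is trivial at $\Sigma_0\setminus\{w\}$. Then intersect each local component of $Z$ with the kernels of the characters $x\mapsto\Psi(x/\bar x)$. We still have $Z_{w'}=K_{w'}^\times$ for $w'\in\Sigma_0\setminus\{w\}$. If $w\in\Sigma_0$, then $[K_w^\times:Z_w]$ divides $[\cE_{v_0}:k_\eta]$, and so divides $p^n$.

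By \eqref{conn}, $\tilde\xi^{(w)}$ is now connected at every finite place. By (C4) there is a prime $P\mid p$ of $F$ different from $w$.

In case (I) we have $P\notin\Sigma_0$. The class $\tilde\xi^{(w)}$ is trivial above all of $\Sigma_0$, by (C2) and \eqref{conn}, and $\Sigma_0$ is admissible by (C3). So Theorem \ref{crit}(a) applies.

In cases (II) and (III), put $\Sigma_1=\Sigma_0\setminus\{w,P\}$. It is large enough by (C3). The required quotients of $p$-power order exist, as noted above in case (II), and because $v_0\mid p$ in case (III). So Theorem \ref{crit}(b) applies.

In every case $K^{\ab}$ splits the image of $\tilde\xi^{(w)}$ in $H^1(K[Z],A)$. This proves Theorem \ref{T2}. \qed

\subsection{Proofs of Theorems \ref{T1} and \ref{T3}}
Every elliptic curve over $\Q$ is modular \cite{BCDT}, and it fails to have potentially good reduction at any prime dividing the denominator of its $j$-invariant. So Theorem \ref{T1} is a special case of Theorem \ref{T2}.

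For Theorem \ref{T3}, recall that Galois extensions prescribed at finitely many places of $k$, real places included, are realized by a solvable Galois extension \cite[Lemma 4.1.2]{CHT}. So $A$ becomes semistable over some totally real solvable extension $k'/k$. It remains modular over $k'$, and Theorem \ref{T2} gives a point over a metabelian extension of $k'$. The Galois closure of this extension over $k$ is solvable. \qed

\section{Further problems}

\begin{prob}
Does a genus one curve over $\Q$ whose Jacobian has integral $j$-invariant always have a metabelian point?
\end{prob}

Our method meets a real obstacle here. Suppose that the curve has period $p$ and has no point over $\Q_\ell$, where $\ell$ is a prime of good reduction whose order modulo $p$ is divisible by $4$. An abelian field $K$ such that $K^{\ab}$ splits the curve must have residue degree divisible by $4$ at $\ell$, so its real subfield $F$ has even degree. If $\pi$ is a principal series at every finite place, then no Shimura curve over $F$ parametrizes the Jacobian. We would not be surprised by a negative answer in this case.

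\begin{prob}
Remove the semistability hypothesis from Theorem \ref{T2} in dimension greater than one.
\end{prob}

This hypothesis was used only in Lemma \ref{local}, to control the $2$-part of $\Gal(E_v/k_v)$. That control is needed only in case (I).

\begin{prob}
Bound the degree of the metabelian point in Theorem \ref{T1} in terms of the Jacobian, the period and the support of the curve.
\end{prob}

Our proof gives no bound, because Corollary \ref{dense} does not say how far up the tower one must go.

\end{document}
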